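# The Communication Complexity of Distributed Least Squares: Exact Moments, Concentration and Optimal Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study least squares problems whose rows are divided between two workers, and ask how many bits the workers must exchange to solve them. In dimension $d$ with condition number $\kappa$, accelerated gradient methods reach error $\epsilon$ after about $\sqrt\kappa\log(1/\epsilon)$ exchanges of a vector. Matching lower bounds have been available only for restricted families of algorithms. We prove that every protocol needs $\Omega(d\min\{d,\sqrt\kappa\log(1/\epsilon)\})$ bits to reach expected error $\epsilon$, for all $\kappa$ between an absolute constant and $(d/\log d)^2$. The protocol may use arbitrary messages, any number of rounds, shared randomness and unlimited local computation. We also give a deterministic protocol with $O(d\sqrt\kappa\log(1/\epsilon))$ bits, so the bound is sharp up to a constant factor until it reaches $d^2$. The proof combines exact moments of Gaussian minors with a Cramér–Rao argument of high order. Lower bounds for distributed convex optimization and for multi-pass streaming regression follow.

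## I. Introduction

We investigate the communication needed to minimize $f(x)=\|Ax-b\|_2^2$ when the data are stored on different machines. Two approaches are in common use. The workers can exchange gradients, which have length $d$, for a number of rounds that grows with the condition number. They can also exchange a Hessian or a sketch of the data, which removes the dependence on conditioning but involves at least $d^2$ numbers. The distributed iterative Hessian sketch of Bartan and Pilanci [1] is of the second kind.

Whether some other protocol improves on both is a basic question in the communication complexity of optimization, a subject begun by Tsitsiklis and Luo [2]. The difficulty is that a worker knows its own data completely. It can invert or factor its block, and it can send any nonlinear function of it. Lower bounds for gradient or matrix–vector oracles do not constrain such messages. We show that these messages give no asymptotic advantage.

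Our method resembles the analysis of Gaussian sketches in [1], which has three steps. Invariance shows that a Gaussian estimator is unbiased up to a scalar. A Wishart moment determines the scalar. A Cramér–Rao inequality then turns exact moments into a lower bound on the error. Our proof has analogous steps for the $k\times k$ minors of a Gaussian matrix, with the transcript of a protocol taking the place of the sketch. Table I lists the results.

**Table I. Summary of results.** The parameter ranges are given in the statements.

| Problem | Bound | Result |
|---|---|---|
| Least squares, expected error $\epsilon$ | $\Omega(d\min\{d,\sqrt\kappa\log(1/\epsilon)\})$ bits | Theorem II.7 |
| Least squares, constant error with probability $2/3$ | $\Omega(d\sqrt\kappa)$ bits | Theorem II.7 |
| Least squares, deterministic protocol | $O(d\sqrt\kappa\log(1/\epsilon))$ bits | Theorem III.1 |
| Smooth convex minimization | $\Omega(d\sqrt{LR^2/\epsilon})$ bits | Corollary IV.1 |
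| Lipschitz convex minimization, error $1/(4d^3)$ | $\Omega(d^2)$ bits | Corollary IV.1 |
| Least squares in $p$ passes | $\Omega(d\min\{d,\sqrt\kappa\log(1/\epsilon)\}/p)$ bits of memory | Corollary IV.2 |

### A. Communication Model

Worker $i\in\{1,2\}$ holds a real matrix $A_i$ with $d$ columns and a vector $b_i$. Stacking them gives $A$ and $b$, so $f=f_1+f_2$ with $f_i(x)=\|A_ix-b_i\|_2^2$. An instance is *admissible* if
$$\kappa^{-1}I\preceq A^TA\preceq I,\qquad \|b\|_2\le1 .$$

In a protocol the workers send bits to each other. Each bit is an arbitrary measurable function of the sender's data, the earlier bits and a shared random seed. The earlier bits and the seed determine who speaks next. At the end, worker 2 outputs a vector $\hat x$. The *cost* is the largest number of bits sent in any execution. The protocol has *expected error* $\epsilon$ if $\mathbb E[f(\hat x)]-f(x^*)\le\epsilon$ on every admissible instance.

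A lower bound for two workers also applies to larger networks, since the data may be placed on two nodes. It then bounds the traffic across every cut separating those nodes.

### B. Notation

The minimizer of $f$ is $x^*$. Logarithms are natural. We write $a\lesssim a'$ if $a\le Ca'$ for an absolute constant $C$. Conjugate transposition is denoted by $X^H$, and $\mathbb C^n$ is identified with $\mathbb R^{2n}$.

For an $n\times n$ matrix $X$, let $\Lambda^kX$ be the matrix of minors $\det X_{IJ}$, indexed by the $k$-element subsets $I,J$ of $\{1,\dots,n\}$. Its trace $\chi_k(X)$ is the $k$th elementary symmetric polynomial of the eigenvalues of $X$.

### C. Related Work

Tsitsiklis and Luo [2] proved that minimizing a sum of two convex functions takes $\Omega(d\log(1/\epsilon))$ bits. Their protocol for general convex functions is quadratic in $d$. Korhonen and Alistarh [3] extended the lower bound to many machines. Vempala, Wang and Woodruff [4] obtained bounds quadratic in $d$ for exact linear systems with unrestricted conditioning, and Ghadiri et al. [5] sharpened the dependence on bit length in several distributed problems. None of these lower bounds grows polynomially with $\kappa$.

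Arjevani and Shamir [6] proved that $\Omega(\sqrt\kappa\log(1/\epsilon))$ rounds are necessary when the points a worker can compute obey a span-type condition. Scaman et al. [7] treat networks under a related condition. For unrestricted messages, [6] gives a quadratic lower bound for a single round, and Dagan, Kur and Shamir [8] give one for a single pass over a stream. We know of no earlier bound of order $d\sqrt\kappa$ for unrestricted interactive protocols.

More is known in query models. Braverman et al. [9], Dereziński, Epperly and Meyer [10], and Shamir [11] bound the number of matrix–vector products needed by randomized solvers. Dorn et al. [12] prove a bound of order $d\min\{d,\sqrt{LR^2/\epsilon}\}$ for exact function values, even for quadratics. These results restrict the questions that may be asked about the matrix, and do not imply communication bounds.

Several of our tools have precedents.

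- The Fisher information bound in [1] builds on [13], and scores of higher order go back to Bhattacharyya [14].
- Our test function plays the role of the dual witnesses used for rank over finite fields [15], [16]. Determinants also serve as witnesses in recent quantum query bounds [17], [18].
- Bounding the correlation of a large set with a polynomial is a familiar step in communication complexity [19], [20]. Deriving polynomial tails from Gaussian isoperimetry is classical [21].
- Iterative refinement with residual checks is used for a query lower bound in [22].
- Our protocol uses the inexact-oracle analysis of [23] and the idea of quantizing prediction errors. Related accelerated methods appear in [24], [25].

### D. Overview of Our Contributions

- We construct a least squares problem whose solution has an exactly computable correlation with a sum of $k\times k$ minors.
- We show that conditioning on an event of probability $e^{-ckn}$ leaves the mean of the $k\times k$ minors of an $n\times n$ unitary matrix exponentially small, for $k\le cn$. The usual tail bound for polynomials of degree $k$ is too weak for this. Antisymmetry supplies the missing factor.
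- We deduce the communication lower bound and give a deterministic protocol that attains it. Together they show that the complexity is $\Theta(d\sqrt\kappa\log(1/\epsilon))$ throughout the range of Theorem II.7 in which $\sqrt\kappa\log(1/\epsilon)\le d$.

### E. Preliminaries on Random Matrices

Throughout, $G$ is an $n\times n$ matrix of independent standard complex Gaussians, so $\mathbb E|G_{ij}|^2=1$. We use the following standard facts.

1. *Minors.* The Cauchy–Binet formula gives $\Lambda^k(XY)=\Lambda^kX\,\Lambda^kY$. Hence
$$\|\Lambda^jZ\|_F^2=\chi_j(Z^HZ)\le\|Z\|_F^{2j}/j!.\tag{1}$$
For $P\succeq0$, Maclaurin's inequality gives $\chi_k(P)\ge\binom nk(\det P)^{k/n}$.
2. *Wishart moments.* Distinct $j\times j$ minors of $G$ are orthogonal in $L^2$, and each has second moment $j!$. The determinant of $G^HG$ is distributed as a product of independent Gamma variables with unit scale and shapes $1,\dots,n$ [26].
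3. *Isoperimetry* [21]. If $\mathbb P(G\in\mathcal B)\ge1/2$, then the Frobenius distance from $G$ to $\mathcal B$ exceeds $r$ with probability at most $e^{-r^2}$.
4. *Characters* [27]. Let $W$ be a Haar distributed $n\times n$ unitary matrix. The Schur polynomials $s_\lambda(W)$, over partitions $\lambda$ with at most $n$ parts, are orthonormal. For $1\le k\le n$ we have $\chi_k=s_{(1^k)}$ and $\operatorname{tr}W^k=\sum_{i=0}^{k-1}(-1)^is_{(k-i,1^i)}(W)$.

### F. Paper Organization

Section II proves the lower bound. Section III gives the matching protocol. Section IV contains applications, and Section V discusses what remains open. The longer proofs are in the Appendix.

## II. Lower Bounds for Distributed Least Squares

Let $U$ and $V$ be independent Haar distributed $n\times n$ unitary matrices. Fix $0<\gamma\le1/4$, and put $\beta=1-\gamma$ and $\rho=\beta^2$. The hard instance is
$$A=\frac12\begin{bmatrix}I&-\beta U\\-\beta V&I\end{bmatrix},\qquad b=\frac12\begin{bmatrix}e_1\\0\end{bmatrix}.\tag{2}$$
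Worker 1 holds the upper block row and worker 2 holds the lower one.

The matrix $2A$ is the identity minus $\beta$ times a unitary matrix. The singular values of $A$ therefore lie in $[\gamma/2,1]$. As a real problem, (2) is admissible with $d=4n$ and $\kappa=4/\gamma^2$. The first complex coordinate of its solution is
$$\xi=e_1^H(I-\rho W)^{-1}e_1,\qquad W=UV .$$
We will show that this one number is hard to estimate accurately.

### B. Closed Form Expressions for the Hard Instance

We first compute the correlation of $\xi$ with $\chi_k(W)$.

**Lemma II.1 (Exact correlation).** For $1\le k\le n$,
$$\mathbb E|\chi_k(W)|^2=1,\qquad \mathbb E\big[\xi\,\overline{\chi_k(W)}\big]=(-1)^{k-1}\frac{\rho^k}{n}.$$

*Proof.* The matrix $W$ is Haar distributed, so the first identity is Fact 4. Expand $\xi=\sum_{j\ge0}\rho^j(W^j)_{11}$. Replacing $W$ by $e^{i\phi}W$ shows that only the term $j=k$ correlates with $\chi_k$. Conjugation by permutation matrices shows that all diagonal entries of $W^k$ have the same correlation with $\chi_k$. By Fact 4, $\mathbb E[\operatorname{tr}W^k\,\overline{\chi_k(W)}]=(-1)^{k-1}$. ∎

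Next we express the minors of a Haar matrix through those of a Gaussian matrix. This is the counterpart for minors of the scalar bias correction in [1].

**Lemma II.2 (Gaussian minors are unbiased up to a scalar).** Write $G=UP$ with $P=(G^HG)^{1/2}$. Then $U$ is Haar distributed, and for $1\le k\le n$,
$$\mathbb E[\Lambda^kG\mid U]=\alpha_k\,\Lambda^kU,\qquad \alpha_k\ge(n/e^2)^{k/2}.$$

### C. Concentration of Gaussian Minors

A short transcript conditions each worker's input on an event that is usually not too rare. The next two results bound the effect of such conditioning.

**Lemma II.3.** Let $F(G)=\sum_{I,J}T_{IJ}\det G_{IJ}$ be a combination of $k\times k$ minors with $\|T\|_F=1$. For every $r\ge0$,
$$\mathbb P\big(|F(G)|>2h(r)\big)\le e^{-r^2},\qquad h(r):=e^{k/2}\Big(\sqrt k+\frac r{\sqrt k}\Big)^k .$$

*Proof sketch.* Expand $F(G+Z)$ in the minors of $Z$. The coefficients have exact second moments by Fact 2, and the minors of $Z$ are small by (1). Thus $F$ is bounded on the whole ball of radius $r$ around a typical $G$, and isoperimetry finishes the argument. The full proof is in the Appendix.

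A general Gaussian chaos of degree $k$ with the same variance can have $r$ where this bound has $r/\sqrt k$. That gain is what allows messages of length proportional to $kn$ below.

**Theorem II.4 (Conditional mean of the minors).** Let $U$ be Haar distributed, and let $\mathcal A$ be an event determined by $U$ with $\mathbb P(\mathcal A)\ge e^{-a}$. For $1\le k\le n$,
$$\big\|\mathbb E[\Lambda^kU\mid\mathcal A]\big\|_F\le7\left[e^{3/2}\left(\sqrt{\frac kn}+\sqrt{\frac a{kn}}\right)\right]^k .$$

### D. Error Lower Bounds via a Score of High Order

The Cramér–Rao inequality applies Cauchy–Schwarz to the estimation error and a score. We do the same with $\chi_k(W)$. Up to the factor $k!$, it is the $k$th complex derivative at $t=0$ of the probability densities proportional to $|\det(I+tW)|^2$. The proof shows that a short transcript retains almost none of this score.

**Theorem II.5.** There is an absolute constant $n_0$ with the following property. Let $n\ge n_0$ and $1/n\le\gamma\le1/4$, and put
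$$k=\lfloor n/2000\rfloor,\qquad m=\lfloor kn/2000\rfloor .$$
If $\hat\xi$ is determined by the seed and the transcript of a protocol of cost at most $m$ run on (2), then
$$\mathbb E|\hat\xi-\xi|^2\ge\frac{\rho^{2k}}{4n^2}.$$

*Proof.* It suffices to prove the bound for each fixed seed. Since $|\xi|\le1/(1-\rho)\le n$, we may project $\hat\xi$ onto the disc of radius $n$ without increasing the error.

The transcript partitions the pairs $(U,V)$ into at most $2^m$ product sets $\mathcal R=\mathcal A\times\mathcal B$. Call $\mathcal R$ *large* if its probability is at least $4^{-m}$.

For a large set, both $\mathcal A$ and $\mathcal B$ have probability at least $e^{-2m}$. Apply Theorem II.4 with $a=2m$, and note that $e^{3/2}(2000^{-1/2}+1000^{-1/2})<1/4$. The matrices $U$ and $V$ remain independent given $\mathcal R$. Writing $\chi=\chi_k(UV)$, we obtain
$$\big|\mathbb E[\chi\mid\mathcal R]\big|=\Big|\operatorname{tr}\big(\mathbb E[\Lambda^kU\mid\mathcal A]\;\mathbb E[\Lambda^kV\mid\mathcal B]\big)\Big|\le49\cdot16^{-k}.$$

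The remaining sets have total probability at most $2^{-m}$. By Cauchy–Schwarz they contribute at most $2^{-m/2}$ to $\mathbb E|\chi|$. Since $\hat\xi$ is constant on each $\mathcal R$,
$$\big|\mathbb E[\hat\xi\,\overline\chi]\big|\le n\big(49\cdot16^{-k}+2^{-m/2}\big)\le\frac{2^{-k}}{2n}\le\frac{\rho^k}{2n}.$$
The second inequality holds for $n\ge n_0$, and the third uses $\rho\ge1/2$. Lemma II.1 now gives
$$\big(\mathbb E|\xi-\hat\xi|^2\big)^{1/2}\ge\big|\mathbb E[(\xi-\hat\xi)\overline\chi]\big|\ge\frac{\rho^k}n-\frac{\rho^k}{2n}.\qquad∎$$

### E. Iterative Refinement and the Communication Bound

Theorem II.5 concerns very high accuracy. To reach every accuracy level, we show that an inexpensive solver can be iterated until it contradicts that theorem.

**Lemma II.6 (Refinement).** Let $0<\epsilon\le1/8$. Suppose that a protocol of cost $B$ achieves $f(\hat x)-f(x^*)\le\epsilon$ with probability at least $1-\delta$ on every admissible instance. Then for every integer $J\ge1$ there is a protocol of cost
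$$J\big(B+O(d\log(\kappa/\epsilon))\big)$$
with the following guarantee. On every admissible instance with $A$ square, the transcript determines a vector $z$ with $\mathbb E\|Az-b\|_2^2\le(\delta+8\epsilon)^J$.

**Theorem II.7 (Communication lower bound).** There are absolute constants $c>0$, $\kappa_0$ and $d_0$ such that the following hold whenever $d\ge d_0$ and $\kappa_0\le\kappa\le(d/\log d)^2$.

1. For $0<\epsilon\le1/64$, every protocol with expected error $\epsilon$ has cost at least
$$c\,d\,\min\{d,\sqrt\kappa\log(1/\epsilon)\}.$$
2. Every protocol that achieves $f(\hat x)-f(x^*)\le1/64$ with probability at least $2/3$ on every admissible instance has cost at least $c\,d\sqrt\kappa$.

Increasing $\kappa$ only enlarges the set of admissible instances. Hence, when $\epsilon\le1/d$, part 1 holds for every $\kappa\ge\kappa_0$. In particular, a guarantee of expected error $1/d$ that does not depend on the condition number requires $\Omega(d^2)$ bits.

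**Remark II.8 (Well-conditioned local objectives).** Let $d=4n$. The proof runs the solver only on the matrices in (2), with varying right-hand sides. Put $D=\frac{1-\beta^2}8\operatorname{diag}(I,-I)$. The workers can replace their objectives by $f_1(x)-x^HDx$ and $f_2(x)+x^HDx$ without communication and without changing the sum. Both quadratic parts then have eigenvalues $(1\pm\beta)^2/8\in[1/(2\kappa),1/2]$. The lower bound therefore also holds for sums of two quadratics that are each strongly convex with condition number at most $\kappa$. Thus protocols with $O(d)$ bits per round need $\Omega(\min\{d,\sqrt\kappa\log(1/\epsilon)\})$ rounds, with no span condition.

## III. A Matching Protocol

Direct rounding of gradients spends about $\log\kappa$ bits per coordinate in each iteration. Algorithm 1 avoids this factor. Each worker keeps its own additive share of the iterates of Nesterov's method. The shares vary smoothly in time, so their rounded values can be predicted from earlier messages.

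Set
$$\tau=(8\kappa)^{-1/2},\qquad\theta=\frac{1-\tau}{1+\tau},\qquad q=1-\frac\tau2,\qquad\sigma_t=\sqrt{\tau q^t}.$$
Let $S$ denote the lag operator, so that $Sy_t=y_{t-1}$.

**Algorithm 1: Accelerated descent with predictive coding.**

Worker $i$ starts from $x_0^{(i)}=y_0^{(i)}=0$. For $t=0,\dots,N$:

1. Worker $i$ rounds $y_t^{(i)}$ to a nearest point $\tilde y_t^{(i)}$ of the grid $(\sigma_t/\sqrt d)\,\mathbb Z^d$.
2. It announces $\tilde y_t^{(i)}$ by sending its integer offset from the grid point nearest to a public prediction. The prediction is zero for $t<4$, and is $[1-(1-S)^3(1-\theta S)]\tilde y_t^{(i)}$ for $t\ge4$. Each integer $u$ is sent in a prefix code of length $O(1+\log(1+|u|))$.
3. Both workers form $\tilde y_t=\tilde y_t^{(1)}+\tilde y_t^{(2)}$.
4. Worker $i$ computes $g_t^{(i)}=\nabla f_i(\tilde y_t)$ and sets
$$x_{t+1}^{(i)}=y_t^{(i)}-\tfrac18g_t^{(i)},\qquad y_{t+1}^{(i)}=x_{t+1}^{(i)}+\theta\big(x_{t+1}^{(i)}-x_t^{(i)}\big).$$

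The output is $\tilde y_N$. The prediction in step 2 involves only the four preceding announcements.

**Theorem III.1.** Let $\kappa\ge1$ and $0<\epsilon\le1/2$. For some $N=O(\sqrt\kappa\log(1/\epsilon))$, Algorithm 1 achieves $f(\tilde y_N)-f(x^*)\le\epsilon$ on every admissible instance and sends $O(d\sqrt\kappa\log(1/\epsilon))$ bits.

## IV. Applications

### A. Distributed Convex Optimization

Here the workers hold general convex functions and wish to minimize their sum.

**Corollary IV.1.** Let $d\ge d_0$.

1. Suppose that $\kappa:=LR^2/(128\epsilon)$ lies in $[\kappa_0,(d/\log d)^2]$. Consider two convex $L$-smooth functions whose sum has a minimizer of norm at most $R$. Minimizing the sum to error $\epsilon$ with probability $2/3$ requires $\Omega(d\sqrt{LR^2/\epsilon})$ bits.
2. Minimizing the sum of two convex $1$-Lipschitz functions on the unit ball to expected error $1/(4d^3)$ requires $\Omega(d^2)$ bits.

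*Proof.* On an admissible instance, each $f_i$ is $2$-smooth and $\|x^*\|_2\le\sqrt\kappa$. For part 1, apply Theorem II.7(2) through the functions $u\mapsto64\epsilon\,f_i(\sqrt\kappa\,u/R)$. For part 2, take $\kappa=(d/\log d)^2$. The functions $u\mapsto f_i(du)/(4d^2)$ are $1$-Lipschitz on the unit ball, which contains $x^*/d$. Apply Theorem II.7(1) with $\epsilon=1/d$. ∎

Part 2 shows that a quadratic dependence on $d$, as in the general protocol of [2], is necessary already at inverse polynomial accuracy.

### B. Multi-Pass Streaming Regression

A streaming algorithm reads the rows of $(A,b)$ in order and retains at most $M$ bits between consecutive rows.

**Corollary IV.2.** In the range of Theorem II.7(1), a randomized algorithm with $p$ passes and expected error $\epsilon$ satisfies
$$pM=\Omega\big(d\min\{d,\sqrt\kappa\log(1/\epsilon)\}\big).$$

*Proof.* The workers simulate the algorithm by handing over its memory, at a cost of at most $2pM$ bits. ∎

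This gives a multi-pass counterpart of the quadratic memory bound in [8]. For example, with $\kappa=d^2$ and $\epsilon=1/d$, memory $d^{2-\eta}$ forces $\Omega(d^\eta)$ passes.

## V. Discussion

We have determined the communication complexity of two-worker least squares up to a constant factor whenever $\kappa_0\le\kappa\le(d/\log d)^2$, $\epsilon\le1/64$ and $\sqrt\kappa\log(1/\epsilon)\le d$. In this range, local computation and nonlinear messages do not improve on a suitably encoded accelerated gradient method.

Some refinements are not settled here.

- The factor $\log(1/\epsilon)$ is proved for expected error, which includes deterministic protocols. With a constant failure probability, we prove only $\Omega(d\sqrt\kappa)$.
- For $\kappa>(d/\log d)^2$ and constant $\epsilon$, our bound is $\Omega(d^2/\log d)$. The loss comes from the factor $1/n$ in Lemma II.1.
- Once $\sqrt\kappa\log(1/\epsilon)$ exceeds $d$, we do not determine the logarithmic factors beyond $d^2$. We also do not treat $\kappa<\kappa_0$.

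## Appendix: Proofs

### A. Proofs of Theorems and Lemmas in Section II

**Proof of Lemma II.2.** The law of $G$ is invariant under left multiplication by unitary matrices. Hence $U$ is Haar distributed and independent of $P$, and
$$\mathbb E[\Lambda^kG\mid U]=\Lambda^kU\;\mathbb E[\Lambda^kP].$$

The law of $P$ is invariant under unitary conjugation. Conjugating by diagonal sign matrices shows that $\mathbb E\det P_{IJ}=0$ for $I\ne J$. Conjugating by permutation matrices shows that all principal minors have the same mean. Thus $\mathbb E[\Lambda^kP]=\alpha_kI$. By Maclaurin's and Jensen's inequalities,
$$\alpha_k=\frac{\mathbb E\chi_k(P)}{\binom nk}\ge\mathbb E(\det P)^{k/n}\ge\exp\Big(\frac k{2n}\,\mathbb E\log\det G^HG\Big).$$

The logarithm of a Gamma variable of shape $j$ has mean at least $\log j-1/j$. By Fact 2,
$$\mathbb E\log\det G^HG\ge\log n!-n\ge n\log n-2n .$$
This gives $\alpha_k\ge(n/e^2)^{k/2}$. ∎

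**Proof of Lemma II.3.** The expansion of the determinant of a sum gives
$$F(G+Z)=\sum_{j=0}^k\ \sum_{|I'|=|J'|=j}T^{(j)}_{I'J'}(G)\,\det Z_{I'J'},$$
where
$$T^{(j)}_{I'J'}(G)=\sum_{I\supseteq I',\,J\supseteq J'}\pm\,T_{IJ}\det G_{I\setminus I',\,J\setminus J'} .$$
For fixed $(I',J')$, the minors of $G$ in the last sum are distinct. Each pair $(I,J)$ contains $\binom kj^2$ pairs $(I',J')$. Fact 2 therefore gives the exact moment
$$\mathbb E\|T^{(j)}(G)\|_F^2=\binom kj^2(k-j)!.$$

By Cauchy–Schwarz and (1), every $Z$ with $\|Z\|_F\le r$ satisfies
$$|F(G+Z)|\le\Psi(G):=\sum_{j=0}^k\frac{r^j}{\sqrt{j!}}\,\|T^{(j)}(G)\|_F .$$
Using $(k-j)!\le k^{k-j}$ and $1/j!\le e^k/k^j$, we find
$$\mathbb E\Psi(G)\le\sum_{j=0}^k\binom kjr^j\sqrt{\frac{(k-j)!}{j!}}\le e^{k/2}\sum_{j=0}^k\binom kj\Big(\frac r{\sqrt k}\Big)^j\big(\sqrt k\big)^{k-j}=h(r).$$

By Markov's inequality, the closed set $\mathcal B=\{\Psi\le2h(r)\}$ has probability at least $1/2$. We have $|F|\le2h(r)$ at every point within distance $r$ of $\mathcal B$. Fact 3 completes the proof. ∎

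**Proof of Theorem II.4.** Realize $U$ as the polar factor of $G$. By Lemma II.2,
$$M:=\mathbb E[\Lambda^kG\mid\mathcal A]=\alpha_k\,\mathbb E[\Lambda^kU\mid\mathcal A].$$
We may assume $M\ne0$. Take $T=\overline M/\|M\|_F$ in Lemma II.3, so that $\|M\|_F=\mathbb E[F(G)\mid\mathcal A]$. For every $u\ge0$,
$$\mathbb P\big(|F(G)|>2h(\sqrt{a+u})\;\big|\;\mathcal A\big)\le e^{a}e^{-(a+u)}=e^{-u}.$$
Moreover,
$$h(\sqrt{a+u})\le h(\sqrt a)\Big(1+\frac{\sqrt u}k\Big)^k\le h(\sqrt a)\,e^{(1+u)/2}.$$
Integrating against the exponential distribution gives
$$\|M\|_F\le2h(\sqrt a)\int_0^\infty e^{(1+u)/2}e^{-u}\,du=4\sqrt e\,h(\sqrt a)\le7h(\sqrt a).$$
Dividing by $\alpha_k\ge(n/e^2)^{k/2}$ proves the theorem. ∎

**Proof of Lemma II.6.** Fix a $\sqrt\epsilon$-net of the ball of radius $2\sqrt\kappa$ in $\mathbb R^d$ with at most $(1+4\sqrt{\kappa/\epsilon})^d$ points. The workers maintain a common vector $z$ and a common number $R>0$ with $\|b-Az\|_2\le R$. Initially $z=0$ and $R=1$. They repeat the following steps $J$ times, with fresh randomness each time.

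1. They run the given protocol with matrix $A$ and right-hand side $b'=(b-Az)/R$. Each worker computes its part of $b'$ locally, and the instance is admissible.
2. Worker 2 announces a net point $\tilde x$ nearest to the output $\hat x$.
3. Worker $i$ sends one bit stating whether $\|A_i\tilde x-b_i'\|_2^2\le4\epsilon$.
4. If both tests pass, they replace $z$ by $z+R\tilde x$ and then $R$ by $\sqrt{8\epsilon}\,R$. Otherwise they change nothing.

The tests ensure that $\|b-Az\|_2\le R$ always holds.

Since $A$ is square and invertible, the optimal value in step 1 is zero. With probability at least $1-\delta$ we therefore have $\|A\hat x-b'\|_2\le\sqrt\epsilon$. In that case $\|\hat x\|_2\le2\sqrt\kappa$, so $\|\tilde x-\hat x\|_2\le\sqrt\epsilon$ and both tests pass.

Each repetition thus multiplies $R^2$ by a factor whose conditional mean is at most $\delta+8\epsilon$. It costs $B+O(d\log(\kappa/\epsilon))$ bits. ∎

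**Proof of Theorem II.7.** Put $n=\lfloor d/4\rfloor$, $\gamma=2/\sqrt\kappa$ and $s=\gamma n$. Use the instance (2), and give worker 1 the equation $x_i=0$ for each of the remaining $d-4n$ coordinates. For $d_0$ large and $\kappa_0\ge64$, we have $n\ge d/5$ and $1/n\le\gamma\le1/4$. Also
$$\frac{2d}{5\sqrt\kappa}\le s\le\frac d{2\sqrt\kappa},\qquad d\le e^{5s/2},\qquad s\ge\log64 .$$
The second relation is where $\kappa\le(d/\log d)^2$ is used.

We have $\rho^{2k}=(1-\gamma)^{4k}\ge e^{-8s}$ and $4n^2\le d^2\le e^{5s}$. By Theorem II.5, there is an absolute constant $c_1>0$ such that every protocol of cost at most $c_1d^2$ satisfies
$$\mathbb E|\hat\xi-\xi|^2\ge e^{-13s}.\tag{3}$$

Consider a protocol of cost $B$ as in part 1, and first assume $\log(1/\epsilon)\le s$. By Markov's inequality, its error exceeds $\sqrt{\epsilon/8}$ with probability at most $\sqrt{8\epsilon}$. Apply Lemma II.6 with these two parameters. The contraction factor is $\sqrt{32\epsilon}$, which is at most $\epsilon^{1/12}$ because $\epsilon\le1/64$.

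For a protocol as in part 2, put $\epsilon=1/64$. Its contraction factor is $1/3+1/8$, which is also at most $\epsilon^{1/12}$.

In either case choose
$$J=\Big\lceil\frac{240s}{\log(1/\epsilon)}\Big\rceil\le\frac{241s}{\log(1/\epsilon)},$$
and let $\hat\xi$ be the first complex coordinate of the resulting vector $z$. Then
$$\mathbb E|\hat\xi-\xi|^2\le\kappa\,\mathbb E\|Az-b\|_2^2\le\kappa\,\epsilon^{J/12}\le e^{5s}e^{-20s}<e^{-13s}.$$
By (3), the refined protocol must cost more than $c_1d^2$. Hence, for absolute constants $c_2>0$ and $C$,
$$B\ge\frac{c_1d^2}J-Cd\log\frac\kappa\epsilon\ge d\log\frac1\epsilon\,\Big(c_2\sqrt\kappa-C(1+\log\kappa)\Big).$$
For $\kappa_0$ large enough, the last factor is at least $c_2\sqrt\kappa/2$. This proves part 2, and proves part 1 when $\log(1/\epsilon)\le s$.

If $\epsilon<e^{-s}$, the protocol also has expected error $e^{-s}$. The case already proved gives $B\gtrsim d\sqrt\kappa\,s\gtrsim d^2$. ∎

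### B. Proof of Theorem III.1

Let $x_t,y_t,g_t$ be the sums of the two workers' shares. They obey the recursion in step 4, with $g_t=\nabla f(\tilde y_t)$ and $\|\tilde y_t-y_t\|_2\le\sigma_t$.

*Convergence.* Put $\ell_t(z)=f(\tilde y_t)+\langle g_t,z-\tilde y_t\rangle-\sigma_t^2$. Then $f(z)=\ell_t(z)+\sigma_t^2+\|A(z-\tilde y_t)\|_2^2$. Applying $\frac12\|u\|_2^2-\|v\|_2^2\le\|u+v\|_2^2\le2\|u\|_2^2+2\|v\|_2^2$ gives
$$\ell_t(z)+\frac{\|z-y_t\|_2^2}{2\kappa}\le f(z)\le\ell_t(z)+2\|z-y_t\|_2^2+3\sigma_t^2 .\tag{4}$$

Define $v_t$ by $(1+\tau)y_t=x_t+\tau v_t$, and put $w_t=(1-\tau)v_t+\tau y_t-x^*$. The recursion gives
$$v_{t+1}=x_t+\frac{x_{t+1}-x_t}\tau=x^*+w_t-\tau\kappa g_t .$$
Let $\Phi_t=f(x_t)-f(x^*)+\|v_t-x^*\|_2^2/(2\kappa)$. Then $\Phi_0\le3/2$.

The upper bound in (4) at $x_{t+1}$, and convexity of the squared norm, give
$$f(x_{t+1})\le\ell_t(y_t)-\tfrac3{32}\|g_t\|_2^2+3\sigma_t^2,$$
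$$\frac{\|v_{t+1}-x^*\|_2^2}{2\kappa}\le\frac{(1-\tau)\|v_t-x^*\|_2^2+\tau\|y_t-x^*\|_2^2}{2\kappa}-\tau\langle g_t,w_t\rangle+\tfrac1{16}\|g_t\|_2^2 .$$
Next apply the lower bound in (4) at $x^*$ and at $x_t$, with weights $\tau$ and $1-\tau$. Since $\tau(y_t-x^*)+(1-\tau)(y_t-x_t)=\tau w_t$, we get
$$\ell_t(y_t)-f(x^*)+\frac{\tau\|y_t-x^*\|_2^2}{2\kappa}\le(1-\tau)\big(f(x_t)-f(x^*)\big)+\tau\langle g_t,w_t\rangle .$$
Adding the last three inequalities yields
$$\Phi_{t+1}\le(1-\tau)\Phi_t-\tfrac1{32}\|g_t\|_2^2+3\tau q^t .$$

Induction gives $\Phi_t\le6q^t$. Dividing the inequality by $q^t$, using $1-\tau\le q$ and summing gives
$$\sum_{t<N}\frac{\|g_t\|_2^2}{\sigma_t^2}\le\frac{48}\tau+96N .\tag{5}$$
Also
$$\|A(\tilde y_N-x^*)\|_2\le2\sqrt{\Phi_N}+\sqrt{\Phi_{N-1}}+\sigma_N\lesssim q^{N/2}.$$
So $N=\lceil C\tau^{-1}\log(1/\epsilon)\rceil$ achieves error $\epsilon$ for a sufficiently large absolute constant $C$.

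*Communication.* We have $\|x_t-x_{t-1}\|_2=\tau\|v_t-x_{t-1}\|_2\lesssim q^{t/2}$. Hence $\|y_t-y_{t-1}\|_2\lesssim q^{t/2}$. Eliminating $x^{(i)}$ from step 4 gives, for $t\ge2$,
$$(1-S)(1-\theta S)\,y_t^{(i)}=-\tfrac18(1+\theta-\theta S)\,g_{t-1}^{(i)} .\tag{6}$$

Sum (6) over $i$ and use $1-\theta\le2\tau$ and $\tau q^{t/2}\le\sigma_t$. Including the rounding errors, we obtain
$$\|(1-S)^2\tilde y_t\|_2\lesssim\sigma_t+\|g_{t-1}\|_2+\|g_{t-2}\|_2 .$$
The local gradients are affine, so $(1-S)^2g_t^{(i)}=2A_i^TA_i(1-S)^2\tilde y_t$. Apply $(1-S)^2$ to (6). For $t\ge4$, the prediction error in step 2 then satisfies
$$D_t^{(i)}:=\big\|(1-S)^3(1-\theta S)\,\tilde y_t^{(i)}\big\|_2\lesssim\sigma_t+\sum_{j=2}^4\|g_{t-j}\|_2 .$$

By concavity of the logarithm, the corresponding message has length
$$O\big(d\log(2+D_t^{(i)}/\sigma_t)\big)=O\big(d+d\,(D_t^{(i)}/\sigma_t)^2\big).$$
By (5), these lengths sum to $O(dN)$. For $t<4$ the announced vectors have norm $O(1)$, and each costs $O(d\log(2\kappa))=O(dN)$ bits. The total is $O(d\sqrt\kappa\log(1/\epsilon))$. ∎

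## References

[1] B. Bartan and M. Pilanci, "Distributed sketching for randomized optimization: Exact characterization, concentration and lower bounds," arXiv:2203.09755, 2022.

[2] J. N. Tsitsiklis and Z.-Q. Luo, "Communication complexity of convex optimization," *J. Complexity*, 1987.

[3] J. H. Korhonen and D. Alistarh, "Towards tight communication lower bounds for distributed optimisation," *NeurIPS*, 2021.

[4] S. Vempala, R. Wang and D. P. Woodruff, "The communication complexity of optimization," *SODA*, 2020.

[5] M. Ghadiri, Y. T. Lee, S. Padmanabhan, W. Swartworth, D. P. Woodruff and G. Ye, "Improving the bit complexity of communication for distributed convex optimization," *STOC*, 2024.

[6] Y. Arjevani and O. Shamir, "Communication complexity of distributed convex learning and optimization," *NeurIPS*, 2015.

[7] K. Scaman, F. Bach, S. Bubeck, Y. T. Lee and L. Massoulié, "Optimal algorithms for smooth and strongly convex distributed optimization in networks," *ICML*, 2017.

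[8] Y. Dagan, G. Kur and O. Shamir, "Space lower bounds for linear prediction in the streaming model," *COLT*, 2019.

[9] M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth, "The gradient complexity of linear regression," *COLT*, 2020.

[10] M. Dereziński, E. N. Epperly and R. A. Meyer, "The matrix-vector complexity of $Ax=b$," arXiv:2602.04842, 2026.

[11] O. Shamir, "A simple complexity lower bound for solving $Ax=b$," arXiv:2609.10874, 2026.

[12] Y. Dorn et al., "Lower bounds for gradient-free convex optimization and convex-concave saddle-point problems," arXiv:2610.00345, 2026.

[13] S. Sridhar, M. Pilanci and A. Özgür, "Lower bounds and a near-optimal shrinkage estimator for least squares using random projections," *IEEE J. Sel. Areas Inf. Theory*, 2020.

[14] A. Bhattacharyya, "On some analogues of the amount of information and their use in statistical estimation," *Sankhyā*, 1946.

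[15] X. Sun and C. Wang, "Randomized communication complexity for linear algebra problems over finite fields," *STACS*, 2012.

[16] A. A. Sherstov and A. A. Storozhenko, "The communication complexity of approximating matrix rank," *FOCS*, 2024.

[17] A. M. Childs, "Quantum lower bounds for convex optimization and real matrix-vector query problems," arXiv:2609.05679, 2026.

[18] B. Augustino et al., "Near-optimal quantum lower bounds for convex optimization via Fourier rank," arXiv:2609.09035, 2026.

[19] D. Gavinsky, J. Kempe, I. Kerenidis, R. Raz and R. de Wolf, "Exponential separations for one-way quantum communication complexity, with applications to cryptography," *STOC*, 2007.

[20] B. Klartag and O. Regev, "Quantum one-way communication can be exponentially stronger than classical communication," *STOC*, 2011.

[21] M. Ledoux and M. Talagrand, *Probability in Banach Spaces*. Springer, 1991.

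[22] W. Wu and C. Fang, "Randomized matvec lower bounds for simplex-based matrix games," arXiv:2610.02095, 2026.

[23] O. Devolder, F. Glineur and Yu. Nesterov, "First-order methods of smooth convex optimization with inexact oracle," *Math. Program.*, 2014.

[24] C.-Y. Lin, V. Kostina and B. Hassibi, "Differentially quantized gradient methods," *IEEE Trans. Inf. Theory*, 2022.

[25] A. Tyurin and P. Richtárik, "2Direction: Theoretically faster distributed training with bidirectional communication compression," *NeurIPS*, 2023.

[26] N. R. Goodman, "The distribution of the determinant of a complex Wishart distributed matrix," *Ann. Math. Statist.*, 1963.

[27] P. Diaconis and M. Shahshahani, "On the eigenvalues of random matrices," *J. Appl. Probab.*, 1994.
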